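\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=27truemm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title[Mutation invariance of the tau-invariant]{Four-block diagrams and the mutation invariance of the tau-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ozsv\'ath--Szab\'o $\tau$-invariant is unchanged by Conway mutation.
The same holds for the instanton $\tau$-invariant, for the values $\Upsilon(2/q)$, and for every integer-valued concordance homomorphism that bounds the slice genus and is insensitive to string orientation.
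The proof places four tangles in one diagram that splits along a sphere in two ways, and combines the K\"unneth formula with a parity argument.
As an application, we show that the values of any integer-valued slice-torus invariant on satellites of wrapping number two and winding number zero are governed by a concordance homomorphism.
\end{abstract}
\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OS-tau} and Rasmussen \cite{Ras-thesis} extracted from knot Floer homology an integer $\tau(K)$, which is additive under connected sums and bounds the smooth slice genus.
Sarkar \cite{Sarkar} later established the genus bound inside grid homology.

Conway mutation removes a four-ended tangle from a knot, turns it by a half rotation, and glues it back.
Kearton \cite{Kearton} noticed that it can change the concordance class.
Kirk and Livingston \cite{KirkL} showed that this happens even for positive mutations, and Kim and Livingston \cite{KimL} showed that a general mutation can change the slice genus by any amount.
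The Conway knot is a positive mutant of a slice knot, and Piccirillo \cite{Piccirillo} proved that it is not slice.
It is therefore a basic question whether $\tau$ can distinguish a knot from its mutants.

Bigraded knot Floer homology does distinguish some mutants \cite{OS-mutation}.
Baldwin and Levine \cite{BL} conjectured that the $\delta$-graded group $\widehat{HFK}$ does not, and Zibrowius \cite{Zib} proved this over $\mathbb{Z}/2$.
His theorem does not decide the question for $\tau$, which is read from the filtered complex and not from that group.
The closest earlier result is on the Khovanov side.
Kotelskiy, Watson, and Zibrowius \cite{KWZ} proved that the Rasmussen invariant over any field is mutation invariant, using their classification of Bar-Natan tangle complexes by immersed curves.
To our knowledge, the question for $\tau$ has remained open.

In this paper, we answer it.
Our construction has a formal resemblance to Kubota's proof of the K\"unneth formula in grid homology \cite{Kubota}.
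He puts two diagrams in the diagonal blocks of a larger one and compares completions that differ only at the center.
One completion is the connected sum.
Another has a \emph{cut edge}, an edge crossing a splitting sphere once.
Its homology vanishes, and this forces the K\"unneth formula.
Thus a connection that crosses a splitting sphere once has no cost.

We fill all four blocks with tangles, so that the diagram has two splitting spheres.
Joining the blocks by rows gives two copies of a knot, and joining them by columns gives two copies of its mutant.
Four band moves at the center lead from rows to columns.
The first and the last are cut edges, one for each sphere, so by the K\"unneth formula they do not change $\tau$.
The other two change $\tau$ by at most one in total.
Since every knot occurs twice, the change is even, and so it is zero.
We carry this out with links instead of chain complexes, which makes it available for other invariants.

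\subsection{Tangles and mutation}
We work in the smooth category.
Write $S^3=\mathbb{R}^3\cup\{\infty\}$ with coordinates $(x_1,x_2,x_3)$.
For $k=1,\dots,4$, put $h_k=2k-5$ and $p_k=(0,0,h_k)$.
Fix signs $o_1,\dots,o_4$, two positive and two negative.

\begin{dfn}
A \textbf{left tangle} is a compact oriented $1$-manifold properly embedded in $\{x_1\le0\}$, with boundary $\{p_1,\dots,p_4\}$, whose direction at $p_k$ is $o_k\,\partial/\partial x_1$.
A \textbf{right tangle} is defined in the same way in $\{x_1\ge0\}$.
\end{dfn}

A left tangle $T$ and a right tangle $C$ form an oriented link $T\cup C$.
The rotation $\mu(x_1,x_2,x_3)=(x_1,-x_2,-x_3)$ preserves both half-spaces and exchanges $p_1\leftrightarrow p_4$ and $p_2\leftrightarrow p_3$.
It either preserves all four signs or reverses all four.
We call the first case \textbf{positive}.
For a tangle $C$, let $\mu C$ be its image under $\mu$, with all orientations reversed if we are not in the positive case.
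Then $\mu C$ is a tangle with the same signs as $C$, and $\mu(\mu C)=C$.

\begin{dfn}
The link $T\cup\mu C$ is a \textbf{mutant} of $T\cup C$.
In the positive case it is a \textbf{positive mutant}.
\end{dfn}

Every Conway mutation has this form in suitable coordinates.
Since $\mu$ preserves each of the three pairings of $p_1,\dots,p_4$, mutation preserves the number of components.

We write $L^r$ for $L$ with all orientations reversed, $\mathcal{C}$ for the concordance group of oriented knots, $-K$ for the concordance inverse of $K$, and $g_4$ for the slice genus.

\begin{dfn}
A \textbf{slice homomorphism} is a homomorphism $\phi\colon\mathcal{C}\to\mathbb{R}$ with $|\phi(K)|\le g_4(K)$ for all $K$.
It is \textbf{integral} if its values are integers, and \textbf{reversible} if $\phi(K^r)=\phi(K)$ for all $K$.
It is a \textbf{slice-torus invariant} if it equals $g_4$ on positive torus knots.
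\end{dfn}

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $K'$ be a mutant of a knot $K$.
\begin{enumerate}
\item We have $\tau(K')=\tau(K)$, with coefficients in any field.
\item Let $\phi$ be a slice homomorphism. Assume that $\phi$ is reversible or that the mutation is positive. Then $|\phi(K')-\phi(K)|\le\frac12$. In particular, $\phi(K')=\phi(K)$ if $\phi$ is integral.
\end{enumerate}
\end{thm}

Part (2) applies to the instanton invariant $\tau^\sharp$ of Baldwin and Sivek \cite{BS}, and it recovers the theorem of \cite{KWZ} on Rasmussen invariants.
Reversibility cannot be dropped for general mutations, because $J\#K^r$ is a mutant of $J\#K$ \cite{Kearton}.

Theorem \ref{thm:main} comes from the following statement, which does not mention mutation.

\begin{thm}\label{thm:exchange}
Let $T_1,T_2$ be left tangles, let $C_1,C_2$ be right tangles, and put $L_{ij}=T_i\cup C_j$.
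Then a connected sum $L_{12}\#L_{21}$ is obtained from a connected sum $L_{11}\#L_{22}$ by two oriented band moves.
If the four links $L_{ij}$ are knots, then
\begin{equation}\label{eq:genus}
g_4\bigl(L_{11}\#L_{22}\#(-L_{12})\#(-L_{21})\bigr)\le1,
\end{equation}
and every slice homomorphism $\phi$ satisfies
\begin{equation}\label{eq:exchange}
\bigl|\phi(L_{11})+\phi(L_{22})-\phi(L_{12})-\phi(L_{21})\bigr|\le1.
\end{equation}
\end{thm}

Cutting and regluing in this way is a four-term relative of the constructions behind Wall's non-additivity formula \cite{Wall} and the signature cocycle of Gambaudo and Ghys \cite{GG}.

For the Upsilon invariant of Ozsv\'ath, Stipsicz, and Szab\'o \cite{OSS}, we obtain the following.

\begin{cor}\label{cor:upsilon}
Let $K'$ be a mutant of a knot $K$.
Then $\Upsilon_{K'}(2/q)=\Upsilon_K(2/q)$ for every integer $q\ge2$, and $|\Upsilon_{K'}(t)-\Upsilon_K(t)|\le t/2$ for all $t\in[0,1]$.
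\end{cor}

The next corollary shows that the large jumps of the slice genus in \cite{KimL} cannot come from a single positive mutation.

\begin{cor}\label{cor:positive}
If $K'$ is a positive mutant of a knot $K$, then $g_4(K\#(-K'))\le1$.
In particular, $|g_4(K')-g_4(K)|\le1$.
\end{cor}

Cavallo \cite{Cavallo} extended $\tau$ to oriented links by means of grid homology.

\begin{thm}\label{thm:links}
If $L'$ is a mutant of an oriented link $L$, then $\tau(L')=\tau(L)$.
\end{thm}

\begin{rem}
We do not decide whether $\varepsilon$, $\nu^+$, or the remaining values of $\Upsilon$ are mutation invariant.
The parity argument needs an additive invariant whose values are spaced at least as widely as the cost of one handle.
\end{rem}

\subsection{Outline of the paper}
Section \ref{sec:bands} collects what we need about band moves and about the invariants.
Section \ref{sec:blocks} sets up the four-block diagram, and Section \ref{sec:exchange} uses it to prove Theorem \ref{thm:exchange}.
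Theorem \ref{thm:main} is proved in Section \ref{sec:main}, the two corollaries in Section \ref{sec:cor}, and Theorem \ref{thm:links} in Section \ref{sec:links}.
Section \ref{sec:app} contains an application to satellite knots and some examples.

\section{Band moves and the K\"unneth formula}\label{sec:bands}

\subsection{Cut bands}
An \textbf{oriented band} for an oriented link $L$ is an embedded oriented rectangle $Q$ that meets $L$ exactly in two opposite sides, on which the orientations of $L$ and $\partial Q$ agree.
The \textbf{oriented band move} along $Q$ replaces these sides by the other two.
The result is an oriented link with one component more or one component fewer than $L$.
The same rectangle, with the opposite orientation, is an oriented band for the result and undoes the move.

\begin{dfn}
An oriented band $Q$ for $L$ is a \textbf{cut band} if there is a $2$-sphere $\Sigma$, disjoint from $L$, that meets $Q$ transversely in one arc parallel to the two sides $Q\cap L$.
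\end{dfn}

If we shrink a cut band to its core, then $L\cup Q$ becomes a spatial graph with a cut edge in the sense of \cite{Kubota}.

\begin{lem}\label{lem:cut}
Let $Q$ be a cut band for $L$, and let $L_+$ and $L_-$ be the parts of $L$ on the two sides of $\Sigma$.
The band move along $Q$ produces a connected sum $L_+\#L_-$.
\end{lem}

\begin{proof}
The new link meets $\Sigma$ transversely in the two endpoints of the arc $Q\cap\Sigma$.
Close its part on one side of $\Sigma$ by this arc.
The result is $L_\pm$ with one subarc pushed across half of $Q$, so it is isotopic to $L_\pm$.
\end{proof}

\begin{lem}\label{lem:two}
If a knot $J'$ is obtained from a knot $J$ by two oriented band moves, then $g_4(J\#(-J'))\le1$.
\end{lem}

\begin{proof}
The trace of the two moves is an oriented surface in $S^3\times[0,1]$ with boundary $J$ and $J'$.
It is built from $J\times[0,1]$ by attaching two $1$-handles, so it is connected and has Euler characteristic $-2$.
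It has two boundary components, so its genus is one.
Removing a neighborhood of an arc on it from $J$ to $J'$ leaves a genus one surface in $B^4$ bounded by $J\#(-J')$, up to orientation.
\end{proof}

\subsection{The invariants}
We use the following known facts.

\begin{itemize}
\item[(F1)] Over any field, $\tau$ is an integral, reversible slice homomorphism \cite{OS-tau,OS-knots}.
Its additivity is a consequence of the K\"unneth formula for the knot Floer complex of a connected sum.

\item[(F2)] The invariant $\tau^\sharp$ is a slice homomorphism \cite{BS}.
It is reversible because it is defined from Dehn surgeries, and it is integral by \cite{GLW}.
Half of the Rasmussen invariant over any field is also an integral, reversible slice homomorphism \cite{Ras-s,MTV}.

\item[(F3)] For $0<t\le1$, the map $K\mapsto\Upsilon_K(t)/t$ is a reversible slice homomorphism, and $\Upsilon_K(0)=0$ \cite{OSS}.
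For each $K$ and $t$ there are integers $i,j$ with $\Upsilon_K(t)=-(2-t)i-tj$ \cite{Liv-upsilon}.

\item[(F4)] For oriented links, $\tau$ is an integer that satisfies $\tau(L^r)=\tau(L)$, and $\tau(L_1\#L_2)=\tau(L_1)+\tau(L_2)$ for every choice of the summed components.
If an oriented band move from $L_1$ to $L_2$ increases the number of components, then $\tau(L_1)\le\tau(L_2)\le\tau(L_1)+1$.
See \cite{Cavallo,CC}.
\end{itemize}

\section{The preparations of Theorem \ref{thm:exchange}}\label{sec:blocks}

Put $w=x_1+ix_2$, so that $\mathbb{R}^3=\mathbb{C}\times\mathbb{R}$, and let $Z=\{|w|\le1\}$ be the vertical solid cylinder.
Corners of links are smoothed without further mention.

Let $T$ be a left tangle.
We make it straight near its boundary, stretch it in the $x_1$-direction, and flatten it in the $x_2$-direction.
After this isotopy, which fixes the boundary, we may assume that
\begin{itemize}
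\item $T\cap Z$ consists of the four segments $[-1,0]\times\{h_k\}$, and
\item the rest of $T$ lies in the wedge $|\arg w-\pi|<\pi/8$.
\end{itemize}
We arrange a right tangle $C$ in the same way, with the segments $[0,1]\times\{h_k\}$ and the wedge $|\arg w|<\pi/8$.

\begin{dfn}
The \textbf{block} of a tangle is the closure of its part outside $Z$.
For a unit complex number $u$, we denote by $T[u]$ the block of $T$, rotated about the vertical axis so that its endpoints are $(u,h_1),\dots,(u,h_4)$.
We define $C[u]$ in the same way.
\end{dfn}

\begin{lem}\label{lem:pair}
Let $u,v$ be unit complex numbers that make an angle of at least $\pi/2$.
Join $T[u]$ to $C[v]$ by the four straight segments from $(u,h_k)$ to $(v,h_k)$.
The resulting oriented link is isotopic to $T\cup C$.
\end{lem}

\begin{proof}
The two blocks lie in disjoint wedges and meet $Z$ only in their endpoints.
The four segments lie in $Z$ at distinct heights.
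So the union is an embedded link, and it depends continuously on $(u,v)$.
It is oriented because $T$ and $C$ have the same signs.
The admissible pairs $(u,v)$ form an annulus, which is connected.
For $(u,v)=(-1,1)$ the link is $T\cup C$.
\end{proof}

Now take $T_1,T_2,C_1,C_2$ as in Theorem \ref{thm:exchange}, and put
\[
u_{11}=e^{3\pi i/4},\qquad u_{12}=e^{\pi i/4},\qquad u_{21}=e^{5\pi i/4},\qquad u_{22}=e^{7\pi i/4}.
\]
The \textbf{four-block diagram} consists of
\[
\begin{pmatrix}
T_1[u_{11}] & C_1[u_{12}]\\
C_2[u_{21}] & T_2[u_{22}]
\end{pmatrix}.
\]
Each block lies over one open quadrant of the $w$-plane, in the position shown by the matrix.

Let $Q_k\subset Z$ be the horizontal square at height $h_k$ with vertices $(u_{ij},h_k)$.
We call its sides parallel to the $x_1$-axis the \textbf{row sides}, and its sides parallel to the $x_2$-axis the \textbf{column sides}.
Every side joins an endpoint of a $T$-block to an endpoint of a $C$-block.
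We orient it toward the $C$-block if $o_k$ is positive, and toward the $T$-block otherwise.

For $j=0,\dots,4$, let $M_j$ be the union of the four blocks, the column sides of $Q_1,\dots,Q_j$, and the row sides of $Q_{j+1},\dots,Q_4$.
This is an oriented link.
The following picture records the number of strands between its blocks:
\[
M_j\ =\quad
\vcenter{\xymatrix@=30pt{
T_1\ar@{-}[r]^{4-j}\ar@{-}[d]_{j} & C_1\ar@{-}[d]^{j}\\
C_2\ar@{-}[r]_{4-j} & T_2
}}
\]

\begin{lem}\label{lem:band}
For $j=1,\dots,4$, the link $M_j$ is obtained from $M_{j-1}$ by the oriented band move along $Q_j$.
\end{lem}

\begin{proof}
The square $Q_j$ meets $M_{j-1}$ exactly in its row sides, and replacing them by the column sides gives $M_j$.
It remains to check orientations.
If $o_j$ is positive, the row sides run from $u_{11}$ to $u_{12}$ and from $u_{22}$ to $u_{21}$.
Both run clockwise around $Q_j$, while both column sides run counterclockwise.
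If $o_j$ is negative, all four directions are reversed.
In both cases the move is oriented.
\end{proof}

\section{The proof of Theorem \ref{thm:exchange}}\label{sec:exchange}

\begin{proof}[Proof of Theorem \ref{thm:exchange}]
Consider the two spheres
\[
\Sigma_{\mathrm{row}}=\{x_2=0\}\cup\{\infty\},\qquad
\Sigma_{\mathrm{col}}=\{x_1=0\}\cup\{\infty\}.
\]
Both are disjoint from the four blocks.

The link $M_0$ uses only row sides, so it is disjoint from $\Sigma_{\mathrm{row}}$.
By Lemma \ref{lem:pair}, its parts on the two sides of this sphere are $L_{11}$ and $L_{22}$.
The sphere meets $Q_1$ in one arc parallel to the row sides.
Hence $Q_1$ is a cut band for $M_0$, and Lemma \ref{lem:cut} gives
\[
M_1=L_{11}\#L_{22}.
\]

The link $M_4$ uses only column sides, so it is disjoint from $\Sigma_{\mathrm{col}}$.
By Lemma \ref{lem:pair}, its parts on the two sides of this sphere are $L_{12}$ and $L_{21}$.
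The sphere meets $Q_4$ in one arc parallel to the column sides.
Hence $Q_4$ is a cut band for $M_4$.
The move along it returns $M_3$, so
\[
M_3=L_{12}\#L_{21}.
\]

By Lemma \ref{lem:band}, the oriented band moves along $Q_2$ and $Q_3$ take $M_1$ to $M_3$.
This proves the first assertion.

If the four links $L_{ij}$ are knots, then so are $M_1$ and $M_3$, and Lemma \ref{lem:two} gives \eqref{eq:genus}.
Evaluating $\phi$ on the knot in \eqref{eq:genus} gives \eqref{eq:exchange}.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:main}

Fix a mutation, say $L=T\cup C$ and $L'=T\cup\mu C$.
For an oriented link $N$, write $N^*=N$ if the mutation is positive, and $N^*=N^r$ otherwise.

\begin{lem}\label{lem:double}
For $T_1=T$, $T_2=\mu T$, $C_1=C$, and $C_2=\mu C$, we have
\[
L_{11}=L,\qquad L_{22}=L^*,\qquad L_{12}=L',\qquad L_{21}=(L')^*
\]
up to isotopy.
\end{lem}

\begin{proof}
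The formulas for $L_{11}$ and $L_{12}$ are the definitions.
For any right tangle $E$, the link $\mu T\cup\mu E$ is the image of $(T\cup E)^*$ under the rotation $\mu$ of $\mathbb{R}^3$.
Since a rotation is isotopic to the identity,
\begin{equation}\label{eq:rotate}
\mu T\cup\mu E=(T\cup E)^*
\end{equation}
up to isotopy.
Taking $E=C$ gives $L_{22}=L^*$.
Taking $E=\mu C$, for which $\mu E=C$, gives $L_{21}=(L')^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove (2) first.
By hypothesis, $\phi(J^*)=\phi(J)$ for every knot $J$.
Apply Lemma \ref{lem:double} with $L=K$ and $L'=K'$.
All four links $L_{ij}$ are knots, and \eqref{eq:exchange} becomes
\[
|2\phi(K)-2\phi(K')|\le1.
\]
If $\phi$ is integral, the left side is an even integer, so it is zero.

Part (1) follows from part (2) and (F1).
\end{proof}

\begin{rem}
Both cut bands are needed.
The cobordism from $M_0$ to $M_4$ has four saddles.
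Estimating all of them as arbitrary band moves gives only $|2\tau(K)-2\tau(K')|\le2$, and then parity says nothing.
\end{rem}

\section{The proofs of Corollaries \ref{cor:upsilon} and \ref{cor:positive}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:upsilon}]
The case $t=0$ is trivial.
For $0<t\le1$, apply Theorem \ref{thm:main} (2) to $\phi_t(K)=\Upsilon_K(t)/t$, using (F3).
This gives the inequality.
For $t=2/q$, (F3) provides integers $i,j$ with
\[
\phi_t(K)=-\frac{2-t}{t}\,i-j=-(q-1)i-j.
\]
So $\phi_{2/q}$ is integral, and the equality follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:positive}]
Write $K=T\cup C$ and $K'=T\cup\mu C$.
The mutation is positive, so $o_1=o_4$.
Hence the arc of $C$ that ends at $p_1$ has its other end at $p_2$ or $p_3$.
Choose an arc with the same two endpoints whose interior lies in $\{x_1>0,\ x_2>0\}$.
Its image under $\mu$ joins the other two points and has its interior in $\{x_2<0\}$.
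The two arcs therefore form a right tangle $C_0$ with $\mu C_0=C_0$, which pairs the endpoints as $C$ does.

Let $J=T\cup C_0$, which is a knot.
Take $T_1=T$, $T_2=\mu T$, $C_1=C$, and $C_2=C_0$.
Then $L_{11}=K$ and $L_{12}=J$, and \eqref{eq:rotate} gives $L_{22}=J$ and $L_{21}=K'$.
By \eqref{eq:genus},
\[
g_4\bigl(K\#J\#(-J)\#(-K')\bigr)\le1.
\]
This knot is concordant to $K\#(-K')$.
The last assertion follows from the subadditivity of $g_4$.
\end{proof}

\section{The proof of Theorem \ref{thm:links}}\label{sec:links}

\begin{proof}[Proof of Theorem \ref{thm:links}]
By Theorem \ref{thm:exchange} and Lemma \ref{lem:double}, two oriented band moves take a connected sum $M_1=L\#L^*$ to a connected sum $M_3=L'\#(L')^*$.
By (F4), we have $\tau(M_1)=2\tau(L)$ and $\tau(M_3)=2\tau(L')$.

The links $M_1$ and $M_3$ have the same number of components.
So one of the two moves raises that number and the other lowers it.
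By (F4), the raising move changes $\tau$ by $0$ or $1$, and the lowering move changes it by $0$ or $-1$.
Thus $|2\tau(L)-2\tau(L')|\le1$, and $\tau(L)=\tau(L')$.
\end{proof}

\section{An application and examples}\label{sec:app}

In this section, a \textbf{pattern} is an oriented knot $P\subset S^1\times D^2$ that meets a meridian disk transversely in two points of opposite sign.
We write $P_t(K)$ for the satellite with companion $K$ and framing $t$.
Let $U$ be the unknot and $D$ the positive Whitehead pattern, so that $D_0(U)=U$ and $D_{-1}(U)$ is the right-handed trefoil.

Let $\phi$ be an integral slice-torus invariant.
Livingston and Naik \cite{LN} proved that for each knot $K$ there is an integer $t_\phi(K)$ with
\begin{equation}\label{eq:LN}
\phi(D_t(K))=
\begin{cases}
1 & \text{if } t\le t_\phi(K),\\
0 & \text{if } t>t_\phi(K).
\end{cases}
\end{equation}
Hedden \cite{Hedden} showed that $t_\tau=2\tau-1$.
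For the Rasmussen invariant over $\mathbb{Z}/2$, Lewark and Zibrowius \cite{LZ} found a concordance homomorphism that controls such satellites.
For general $\phi$, Park \cite{Park} bounded $t_\phi$ of a connected sum by means of band moves.
Theorem \ref{thm:exchange} shows that a controlling homomorphism always exists.

\begin{thm}\label{thm:satellite}
Let $\phi$ be an integral slice-torus invariant.
There is a homomorphism $\theta\colon\mathcal{C}\to\mathbb{R}$ with the following property.
For each pattern $P$, there are $c_P\in\mathbb{Z}$ and $r_P\in\mathbb{R}\cup\{\infty\}$ such that $\phi(P_t(K))\in\{c_P,c_P+1\}$ for all $K$ and $t$, and
\[
\phi(P_t(K))=
\begin{cases}
c_P+1 & \text{if } \theta(K)-t>r_P,\\
c_P & \text{if } \theta(K)-t<r_P.
\end{cases}
\]
Moreover, $\theta(K)-2\le t_\phi(K)\le\theta(K)$ for all $K$.
\end{thm}

\begin{proof}
Let $G=\mathcal{C}\times\mathbb{Z}$.
Satellite operations respect concordance, so each pattern $P$ defines a function $F_P\colon G\to\mathbb{Z}$ by $F_P(K,t)=\phi(P_t(K))$.

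We can write $P_t(K)=T_{K,t}\cup C_P$.
Here the left tangle $T_{K,t}$ consists of two antiparallel strands that follow the long knot $K$ with framing $t$, and the right tangle $C_P$ depends only on $P$.
So \eqref{eq:exchange} gives
\begin{equation}\label{eq:monge}
\bigl|\bigl(F_P(g)-F_P(h)\bigr)-\bigl(F_R(g)-F_R(h)\bigr)\bigr|\le1
\end{equation}
for all patterns $P,R$ and all $g,h\in G$.
If $R$ is an unknot inside a ball, then $F_R=0$.
Hence $F_P$ takes values in $\{c_P,c_P+1\}$, where $c_P=\min F_P$.

Write $g\succeq h$ if $F_P(g)\ge F_P(h)$ for every pattern $P$.
This preorder is total.
Otherwise $F_P(g)>F_P(h)$ and $F_R(g)<F_R(h)$ for some $P$ and $R$, and the left side of \eqref{eq:monge} is at least $2$.
It is also invariant under translation.
Indeed, for $k=(J,s)$ we have $F_P(g+k)=F_{P'}(g)$, where the pattern $P'$ is obtained by tying $J$, with framing $s$, into the two strands of $P$.
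We write $g\succ h$ if $h\succeq g$ fails.

The next step is the usual proof of H\"older's theorem on ordered groups.
Put $e=(U,-1)$.
Since $F_D(e)=1$ and $F_D(0)=0$, we have $e\succ0$.
For any $g$, \eqref{eq:LN} gives $F_D(\pm g+ne)=1$ for large $n$, so $ne\succ g\succ-ne$ for large $n$.
There is therefore a unique integer $m(g)$ with $(m(g)+1)e\succ g\succeq m(g)e$.
Adding these inequalities for $g$ and $h$ gives
\[
m(g)+m(h)\le m(g+h)\le m(g)+m(h)+1.
\]
Since $G$ is abelian, $\lambda(g)=\lim_{n\to\infty}m(ng)/n$ exists and is a homomorphism.
It satisfies $\lambda(e)=1$, and $g\succeq0$ implies $\lambda(g)\ge0$.
By totality,
\begin{equation}\label{eq:order}
\lambda(g)>\lambda(h)\quad\Longrightarrow\quad F_P(g)\ge F_P(h)\ \text{ for every }P.
\end{equation}

Put $\theta(K)=\lambda(K,0)$, so that $\lambda(K,t)=\theta(K)-t$, and put
\[
r_P=\sup\{\lambda(h)\mid F_P(h)=c_P\}.
\]
If $\lambda(g)>r_P$, then $F_P(g)=c_P+1$ by definition.
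If $\lambda(g)<r_P$, there is $h$ with $F_P(h)=c_P$ and $\lambda(h)>\lambda(g)$, so $F_P(g)=c_P$ by \eqref{eq:order}.

Finally, $c_D=0$, and the values $F_D(0)=0$ and $F_D(e)=1$ force $0\le r_D\le1$.
Applying the formula just proved to $t=t_\phi(K)$ and $t=t_\phi(K)+1$ gives $\theta(K)-t_\phi(K)\ge0$ and $\theta(K)-t_\phi(K)-1\le1$.
\end{proof}

The last inequality determines $\theta$, since two homomorphisms at bounded distance are equal.
For $\phi=\tau$, it gives $\theta=2\tau$.

\begin{exa}
The bound in Theorem \ref{thm:exchange} is attained.
Cut a closed $2$-braid into two halves, and take $T_1=\sigma^0$, $T_2=\sigma^2$, $C_1=\sigma$, and $C_2=\sigma^{-1}$, where $\sigma$ is the positive generator.
Then $L_{21}$ is the right-handed trefoil and the other three knots are trivial.
For $\phi=\tau$, the left side of \eqref{eq:exchange} is $1$.
\end{exa}

\begin{exa}
The Conway knot is not slice and is a positive mutant of a slice knot \cite{Piccirillo}.
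So Corollary \ref{cor:positive} is sharp.
By Theorem \ref{thm:main} (2), every integral slice homomorphism vanishes on the Conway knot.
\end{exa}

\begin{exa}
Exchanging two adjacent columns of a pretzel knot is a mutation, so $\tau$ of a pretzel knot does not depend on the order of its parameters.
For instance, $P(3,7,-3,7,-5)$ has the same $\tau$-invariant as $P(3,-3,7,7,-5)$.
In the latter knot, a band move between the first two columns splits off an unknot and gives a concordance to $P(7,7,-5)$.
This knot is strongly quasipositive up to mirror image and has genus one, so its $\tau$-invariant is $\pm1$ \cite{Liv-tau}.
Hence $|\tau(P(3,7,-3,7,-5))|=1$.
\end{exa}

\end{document}
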